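\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\unit}[1]{\mathrm{U}(#1)}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Twisted averages and Widom's conjecture]{Averages over the unitary group twisted by the determinant, and Widom's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Szeg\H{o}'s averages over $\unit{n}$ with the character $\det^k$ in the integrand. These are Toeplitz determinants whose symbol winds around the origin. We show that Szeg\H{o}'s first limit theorem holds for them, as an upper limit, exactly when the symbol has no analytic continuation to the side of the circle selected by the winding number. We apply this to Widom's conjecture that the eigenvalues of Toeplitz matrices are distributed like the values of the symbol, unless the symbol continues analytically to one side. For piecewise continuous symbols with range of zero area, the conjecture is true whenever a limiting distribution exists. It is also true along a subsequence for Jordan curves, and almost surely for random symbols. As stated, however, it is false for the generic smooth Jordan curve: every measure on the enclosed region that has the correct moments is then a limit point of the eigenvalue distributions.
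\end{abstract}

\maketitle

\section{Introduction}

Averages of multiplicative class functions over compact groups have been studied for a century, at first under the name of Toeplitz determinants. Let $b$ be a bounded function on the unit circle $\T$, with Fourier coefficients $\hat b(j)$. For $g\in\unit n$ with eigenvalues $t_1,\dots,t_n$, put $\Phi_b(g)=\prod_i b(t_i)$. Three lines of work lead to the question considered here.

\begin{itemize}
\item The Haar average $\esp_{\unit n}\Phi_b$ is the determinant $D_n(b)$ of the Toeplitz matrix $T_n(b)=(\hat b(i-j))_{0\le i,j<n}$. The Szeg\H{o} limit theorems give its asymptotics when $b$ has a sufficiently regular logarithm (see \cite{BS,DIK}). Johansson \cite{Jo} treated the other classical groups.

\item Bump and Diaconis \cite{BD} multiplied the integrand by the Weyl character of a fixed partition, and found that this only changes the constant factor in the asymptotics. Dehaye \cite{De} showed that the change is the same for the orthogonal and symplectic groups. See \cite{Pe} for recent work on the corresponding Toeplitz minors.

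\item The characters $\det^k$, of highest weight $(k,\dots,k)$, escape these results and can change the exponential order of the average. Since $\esp_{\unit n}\det^k\Phi_b=D_n(z^kb)$, this is the problem of symbols with nonzero winding number. Formulas going back to Fisher and Hartwig reduce it, for smooth symbols, to a determinant of fixed size (see \cite{BW,Wi}). The difficulty is to bound that determinant from below.
\end{itemize}

Our first goal is to decide when the exponential order changes. Put
$$
L(b)=\limsup_{n\to\infty}|D_n(b)|^{1/n},\qquad M(b)=\exp\int_0^{2\pi}\log|b(e^{i\theta})|\,\frac{d\theta}{2\pi}.
$$
We say that $b$ \emph{extends inward} if $\hat b(-j)$ decays exponentially as $j\to+\infty$. Equivalently, $b$ is the boundary value of a bounded holomorphic function on an annulus $r<|z|<1$. It \emph{extends outward} if $b(1/z)$ extends inward. If $b$ is piecewise continuous, with finitely many jumps, $\Gamma(b)$ is the closed oriented curve obtained from $b(\T)$ by filling in the jumps with line segments.

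\begin{thm}\label{rate}
Let $b\in L^\infty(\T)$.
\begin{enumerate}
\item If $b$ extends neither inward nor outward, then the growth rate $L(z^kb)$ of $\esp_{\unit n}\det^k\Phi_b$ is the same for all $k\in\Z$.
\item Let $b$ be piecewise continuous with $0\notin\Gamma(b)$, and let $\kappa$ be the winding number of $\Gamma(b)$ about $0$. Then
$$L(b)=M(b),$$
unless $\kappa>0$ and $b$ extends inward, or $\kappa<0$ and $b$ extends outward. In those two cases $L(b)<M(b)$.
\end{enumerate}
\end{thm}

The upper limit cannot be replaced by a limit, since $D_n(b)=0$ when $b$ is an odd function and $n$ is odd. Two special cases are classical, and we borrow an idea from each. When the Fourier series of $b$ is finite on one side, the statement belongs to Hadamard's theory of polar singularities \cite{Ha}. When $b$ is $z^{\pm1}$ times a positive weight, it follows from the theorem of Nevai and Totik \cite{NT}.

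The main reason for wanting such a result is that $D_n(a-\lambda)$ is the characteristic polynomial of $T_n(a)$. Let $\mu_n$ be the normalized counting measure of the eigenvalues of $T_n(a)$, with algebraic multiplicity. Let $\mu_a$ be the image under $a$ of the uniform probability measure on $\T$. The eigenvalues are \emph{canonically distributed} if $\mu_n\to\mu_a$ weakly. Szeg\H{o} proved this for real $a$. It fails for $a(z)=z$, where $T_n(a)$ is nilpotent. For Laurent polynomials the true limit was found by Schmidt and Spitzer \cite{SS} and Hirschman \cite{Hi}. In 1990 Widom proposed that analyticity is the only obstruction (\cite{Wi}; see also \cite{BBG,DIK}).

\medskip
\noindent\textbf{Widom's conjecture.} \emph{If $a$ extends neither inward nor outward, then the eigenvalues of $T_n(a)$ are canonically distributed.}
\medskip

Widom proved this for a class of symbols with a single singular point. Symbols of Fisher--Hartwig type were studied by Basor and Morrison \cite{BM}. Tilli \cite{Ti} proved canonical distribution when the essential range has empty interior and does not separate the plane, so that there is no winding.

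Our second goal is to determine in what sense the conjecture is true. Call $a$ \emph{admissible} if it is piecewise continuous and $\Gamma(a)$ has zero area. Every piecewise $C^1$ symbol is admissible. Call $a$ \emph{exceptional} if it extends inward and $\Gamma(a)$ has positive winding number about some point, or if it extends outward and $\Gamma(a)$ has negative winding number about some point. The symbols in Widom's conjecture are not exceptional.

\begin{thm}\label{positive}
Let $a$ be admissible.
\begin{enumerate}
\item If $a$ is not exceptional and $\mu_n$ converges, then its limit is $\mu_a$.
\item If $a$ is not exceptional and at most one component of $\C\setminus\Gamma(a)$ has nonzero winding number, then a subsequence of $\mu_n$ converges to $\mu_a$. This applies in particular when $\Gamma(a)$ is a Jordan curve.
\item If $a$ is exceptional, then no subsequence of $\mu_n$ converges to $\mu_a$.
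\end{enumerate}
\end{thm}

What remains of the conjecture is the existence of the limit, and this fails as badly as it can. Let $\cX$ be either $C^\infty(\T)$, or the Banach space with norm $\sum_j|\hat a(j)|\,\omega_{|j|}$ for a weight such that
$$\omega_j\ge(1+j)^3,\qquad \log\omega_j=o(j).$$
These weights allow Gevrey and quasi-analytic classes. Let $\cJ\subset\cX$ be the open set of symbols that are injective, have nonvanishing derivative, and describe their curve counterclockwise. For $a\in\cJ$ let $\Omega$ be the interior of $\Gamma(a)$, and let $\cM(a)$ be the set of probability measures $\mu$ on $\overline\Omega$ such that
$$\int\lambda^k\,d\mu(\lambda)=\int\lambda^k\,d\mu_a(\lambda)\qquad(k=1,2,\dots).$$

\begin{thm}\label{generic}
For every $a\in\cJ$, all weak limit points of $(\mu_n)$ belong to $\cM(a)$. For all $a$ in a dense $G_\delta$ subset of $\cJ$, the symbol extends neither inward nor outward, and every element of $\cM(a)$ is a limit point of $(\mu_n)$. In particular, Widom's conjecture is false for these symbols.
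\end{thm}

For example, there are smooth symbols arbitrarily close to $z$, extending to neither side, for which $99\%$ of the eigenvalues converge to $0$ along one subsequence. Along another subsequence the eigenvalues are canonically distributed.

The closest earlier results concern Faber polynomials, whose derivatives are the characteristic polynomials of Hessenberg Toeplitz matrices. Kuijlaars and Saff \cite{KS} proved equidistribution of their zeros along subsequences. The lemniscate symbol $z(1+z^{-2})^{1/2}$ is a classical case where the full sequence misbehaves. It extends outward, so it does not contradict the conjecture.\footnote{I recall an informal announcement of a counterexample with a merely continuous symbol, obtained by perturbing this one, but I cannot confirm it or supply a reference. I therefore claim no priority for the bare failure of the conjecture. The proof of Theorem~\ref{generic} does not use that example.}

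Thirdly, Widom's expectation that failures are rare is correct if rarity is measured by probability rather than category. Theorem~\ref{random} shows that a small random perturbation of the Fourier coefficients gives canonical distribution along the full sequence, almost surely.

Section~\ref{background} collects the classical facts that we use. All proofs are in Section~\ref{proofs}, which ends with Theorem~\ref{random} and some remarks on what is left open.

\section{Toeplitz matrices and the unitary group}\label{background}

\subsection{Notation}

\subsubsection*{Matrices.} Rows and columns are numbered from $0$, and matrix norms are operator norms. We have $\|T_n(b)\|\le\|b\|_\infty$. Replacing $b(z)$ by $b(1/z)$ transposes $T_n(b)$. If $b$ continues analytically to the circle of radius $r$, then $T_n(b(r\,\cdot))$ is conjugate to $T_n(b)$ by $\mathrm{diag}(r^i)$. Neither operation changes $D_n$.

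\subsubsection*{Potentials.} For a compactly supported measure we write $U^\mu(\lambda)=\int\log|\lambda-w|\,d\mu(w)$. This function is subharmonic, and its values almost everywhere determine $\mu$. Note that
$$U^{\mu_n}(\lambda)=\frac1n\log|D_n(a-\lambda)|,\qquad U^{\mu_a}(\lambda)=\log M(a-\lambda).$$

\subsection{Szeg\H{o}'s theorem}
The identity $D_n(b)=\esp_{\unit n}\Phi_b$ shows that
\begin{equation}\label{domination}
|D_n(b)|\le D_n(w)\qquad\text{if } |b|\le w.
\end{equation}
If $w$ is bounded above and below by positive constants, Szeg\H{o}'s theorem says that $D_{n+1}(w)/D_n(w)$ decreases to $M(w)$ \cite[Chapter 2]{Si}. Hence so does $D_n(w)^{1/n}$. Taking $w=|b|+\tau$ and letting $\tau\to0$, we get
\begin{equation}\label{upper}
L(z^kb)\le M(b)\qquad(k\in\Z).
\end{equation}

\subsection{Symbols without winding}
The following result is in \cite{GF}; see also \cite[Chapters 1 and 2]{BS}.

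\begin{thm}[Gohberg and Feldman]\label{stable}
Let $b$ be piecewise continuous, and suppose that $\Gamma(b)$ avoids $0$ and has winding number $0$ about it. Then $T_n(b)$ is invertible for all large $n$, and $\|T_n(b)^{-1}\|$ stays bounded.
\end{thm}

By the Avram--Parter theorem \cite[Chapter 5]{BS}, the singular values of $T_n(b)$ are asymptotically distributed like $|b|$. Under the hypotheses of Theorem~\ref{stable} they stay in a compact subset of $(0,\infty)$, so
\begin{equation}\label{nowinding}
|D_n(b)|^{1/n}\longrightarrow M(b).
\end{equation}

\subsubsection*{Remark.} Replacing $b$ by $b'$ moves each singular value by at most $\|b-b'\|_\infty$. Theorem~\ref{stable} and \eqref{nowinding} therefore hold uniformly on families of such symbols that are compact in the supremum norm.

\subsection{Limits of potentials}
All the $\mu_n$ are supported in the disc of radius $\|a\|_\infty$. Suppose that $\mu_n\to\mu$ along a subsequence. Along that subsequence $U^{\mu_n}\to U^\mu$ in $L^1_{\mathrm{loc}}$, and the principle of descent \cite[Section I.6]{ST} gives
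\begin{equation}\label{descent}
\limsup U^{\mu_n}(\lambda)\le U^\mu(\lambda)\qquad\text{for every }\lambda.
\end{equation}
Passing to a further subsequence that converges almost everywhere, we see that
\begin{equation}\label{ae}
U^\mu(\lambda)\le\log L(a-\lambda)\le U^{\mu_a}(\lambda)\qquad\text{for almost every }\lambda.
\end{equation}
Since both potentials are subharmonic, $U^\mu\le U^{\mu_a}$ everywhere. Together with \eqref{nowinding} and \eqref{descent} this gives, for piecewise continuous $a$,
\begin{equation}\label{outside}
U^\mu=U^{\mu_a}\quad\text{wherever $\Gamma(a)$ has winding number $0$.}
\end{equation}

\section{Proofs}\label{proofs}

We start with the mechanism that turns small determinants into analytic continuation. The first step is a lemma of Hadamard \cite{Ha}, which we prove for completeness.

\begin{lemma}\label{hadamard}
Let $(x_n)$ be a complex sequence with $\limsup|x_n|^{1/n}=1$, and suppose that $|x_n^2-x_{n-1}x_{n+1}|\le Cq^n$ for some $q<1$. Then $x_n\ne0$ for large $n$, and $|x_n|^{1/n}\to1$.
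\end{lemma}

\begin{proof}
Choose $0<\theta<\theta_1<1$ with $q<\theta^6$. The sequence $|x_n|\theta_1^{-n}$ is unbounded. Its record values give arbitrarily large $N$ with
$$|x_N|\ge\theta_1^N,\qquad |x_N|\ge\theta_1|x_{N-1}|.$$
For such $N$, if large, $|x_{N-1}x_{N+1}|\ge\theta_1^{2N}-Cq^N\ge\theta^{2N}$ and $|x_{N+1}|\le\theta^{-N}$. Hence $|x_{N-1}|\ge\theta^{3N}$.

Put $s_m=x_m/x_{m-1}$, so that $|s_N|\ge\theta_1$. Suppose that $|s_m|\ge\theta$ for $N\le m\le n$. Then $|x_m|\ge\theta^{3(m+1)}$ for $N-1\le m\le n$, and so
$$|s_{m+1}-s_m|=\frac{|x_{m+1}x_{m-1}-x_m^2|}{|x_mx_{m-1}|}\le C\theta^{-3}(q\theta^{-6})^m\qquad(N\le m\le n).$$
If $N$ is large enough, the sum of the right side over all $m\ge N$ is less than $\theta_1-\theta$. Thus $|s_{n+1}|\ge\theta$, and the induction continues. It follows that $s_n$ converges to a nonzero limit. The modulus of that limit is $\lim|x_n|^{1/n}$, which must be $1$.
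\end{proof}

\begin{prop}\label{continuation}
Let $b\in L^\infty(\T)$ and $L_k=L(z^kb)$. If $L_1<L_0$ and $L_1L_{-1}<L_0^2$, then $b$ extends inward.
\end{prop}

\begin{proof}
Multiplying $b$ by a constant, we may assume $L_0=1$. The Desnanot--Jacobi identity for $T_{n+1}(b)$ reads
$$D_n(b)^2-D_{n-1}(b)D_{n+1}(b)=D_n(zb)\,D_n(z^{-1}b).$$
The right side is exponentially small. By Lemma~\ref{hadamard}, $D_n(b)\ne0$ for large $n$ and $|D_n(b)|^{1/n}\to1$.

For these $n$ there are unique Laurent polynomials
$$u_n=1+\dots+\alpha_nz^{-n},\qquad v_n=1+\dots+\beta_nz^n$$
such that $\widehat{bu_n}(-j)=\widehat{bv_n}(j)=0$ for $1\le j\le n$. Cramer's rule gives $\alpha_n=\pm D_n(zb)/D_n(b)$ and $\beta_n=\pm D_n(z^{-1}b)/D_n(b)$. Hence
$$\limsup|\alpha_n|^{1/n}=L_1,\qquad\limsup|\beta_n|^{1/n}=L_{-1}.$$
These polynomials satisfy Baxter's recurrences \cite{Ba}:
$$u_{n+1}=u_n+\alpha_{n+1}z^{-n-1}v_n,\qquad v_{n+1}=v_n+\beta_{n+1}z^{n+1}u_n.$$
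Indeed, $u_{n+1}-\alpha_{n+1}z^{-n-1}v_n$ has the properties that define $u_n$, and the second relation is checked in the same way.

Choose $r$ with $L_1<r<1$ and $rL_{-1}<1$, and put $\|f\|_r=\sum_j|\hat f(j)|r^j$. The numbers $\epsilon_n=|\alpha_n|r^{-n}+|\beta_n|r^n$ are summable, and
$$\|u_{n+1}-u_n\|_r+\|v_{n+1}-v_n\|_r\le\epsilon_{n+1}\bigl(\|u_n\|_r+\|v_n\|_r\bigr).$$
So the norms stay bounded and $u_n$ converges for $\|\cdot\|_r$. The limit $u$ is holomorphic in $|z|>r$, with $u(\infty)=1$. The convergence is uniform on $\T$, so all negative Fourier coefficients of $bu$ vanish. That is, $bu\in H^\infty$.

Write $u=p\tilde u$, where $p$ is a polynomial with all its zeros on $\T$, and $\tilde u$ is holomorphic and nonzero near $\T$. Since $p$ is outer and $b\tilde u=bu/p$ is bounded on $\T$, Smirnov's theorem gives $b\tilde u\in H^\infty$. The Fourier coefficients of $1/\tilde u$ decay exponentially. Hence so do the negative Fourier coefficients of $b=(b\tilde u)/\tilde u$.
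\end{proof}

\subsection{Discussion of Theorem~\ref{rate}}
Multiplication by $z^k$ does not affect whether a symbol extends. Proposition~\ref{continuation} thus applies at every index $k$, and it has a mirror image obtained from $z\mapsto1/z$.

\begin{proof}[Proof of Theorem~\ref{rate}]
(1) If $L_k^2>L_{k-1}L_{k+1}$ for some $k$, then one of $L_{k\pm1}$ is smaller than $L_k$, and $b$ extends to one side. Therefore $L_k^2\le L_{k-1}L_{k+1}$ for all $k$. If one $L_k$ vanishes, they all do. Otherwise $\log L_k$ is convex on $\Z$. It is bounded above by \eqref{upper}, so it is constant.

(2) The case $\kappa=0$ is \eqref{nowinding}, and by symmetry we may assume $\kappa>0$. Then $L_{-\kappa}=M(b)$ by \eqref{nowinding}. If $L_0<M(b)$, there is a $k$ with $L_k=M(b)>L_{k+1}$. Since $L_{k-1}\le M(b)$, Proposition~\ref{continuation} applies to $z^kb$, and $b$ extends inward.

Conversely, suppose that $b$ extends inward. The boundary values of a bounded holomorphic function have no jumps, by Lindel\"of's theorem. So $b$ is continuous, and its extension is continuous up to $\T$. On a thin annulus it equals $z^\kappa e^f$ with $f$ holomorphic. For $r<1$ close to $1$ we obtain
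\[L(b)=L(b(r\,\cdot))\le M(b(r\,\cdot))=r^\kappa M(b)<M(b).\qedhere\]
\end{proof}

\subsection{Discussion of Theorem~\ref{positive}}

\begin{proof}[Proof of Theorem~\ref{positive}]
If $a$ is not exceptional, Theorem~\ref{rate} gives
\begin{equation}\label{attained}
\limsup_{n\to\infty}U^{\mu_n}(\lambda)=U^{\mu_a}(\lambda)\qquad\text{for every }\lambda\notin\Gamma(a).
\end{equation}

(1) Let $\mu_n\to\mu$. By \eqref{descent} and \eqref{attained}, $U^\mu\ge U^{\mu_a}$ off $\Gamma(a)$. The reverse inequality always holds. As $\Gamma(a)$ has zero area, $\mu=\mu_a$.

(2) If there is no component with nonzero winding number, use \eqref{outside}. Otherwise take a point $\lambda_0$ in that component. Choose a subsequence along which $U^{\mu_n}(\lambda_0)\to U^{\mu_a}(\lambda_0)$ and $\mu_n$ converges, say to $\mu$. On the component, $U^\mu-U^{\mu_a}$ is subharmonic and nonpositive. It vanishes at $\lambda_0$ by \eqref{descent}, hence identically by the maximum principle. The other components are covered by \eqref{outside}, so $\mu=\mu_a$.

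(3) By Theorem~\ref{rate}, $L(a-\lambda)<M(a-\lambda)$ on a nonempty open set. Then \eqref{ae} rules out $\mu=\mu_a$.
\end{proof}

\subsection{Discussion of Theorem~\ref{generic}}
The plan is to start from a Laurent polynomial and to place a fixed proportion of the eigenvalues of $T_n$ at prescribed points, by an exponentially small change of the symbol. The proportion must depend only on the geometry of the curve and not on the degree of the polynomial. Baire's theorem then does the rest.

We first describe the operator that will appear as the derivative of the characteristic polynomial with respect to the symbol. Let $a\in\cJ$ be a Laurent polynomial and $\Gamma=\Gamma(a)$. The Laurent polynomial
$$Q(z,t)=\frac{a(z)-a(t)}{z-t}$$
has no zero on $\T^2$. Its two winding numbers are equal by symmetry. Their sum is the winding number of $Q(t,t)=a'(t)$, which is $0$ because the tangent $ita'(t)$ turns once. So there is an $R>1$ such that $\log Q$ is holomorphic near the set $R^{-1}\le|z|,|t|\le R$. Splitting $\log Q$ into negative, zero and positive powers of $z$, we write
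$$Q(z,t)=Q_-(z,t)\,Q_0(t)\,Q_+(z,t).$$
The map $a$ is conformal on the annulus $R^{-1}\le|t|\le R$. It sends the part $|t|<1$ into $\Omega$ and the part $|t|>1$ outside $\overline\Omega$.

For $\lambda\in\Omega$, the symbol
$$b^\lambda(z)=\frac{a(z)-\lambda}{z}$$
has winding number $0$. Splitting its logarithm in the same way gives $b^\lambda=b^\lambda_-\,G(\lambda)\,b^\lambda_+$, with $b_-^\lambda(\infty)=b_+^\lambda(0)=1$. Define holomorphic functions $y_j$ and $w_j$ on $\Omega$ by
$$\frac1{b^\lambda_-(z)}=\sum_{j\ge0}y_j(\lambda)z^{-j},\qquad\frac1{b^\lambda_-(z)^2}=\sum_{j\ge0}w_j(\lambda)z^{-j}.$$
If $\lambda=a(t)$ with $R^{-1}<|t|<1$, then
$$G(\lambda)=Q_0(t),\qquad b_-^\lambda(z)=(1-t/z)\,Q_-(z,t).$$
Hence $G$, $y_j$ and $w_j$ continue holomorphically across $\Gamma$, and $|G(\lambda)|=M(a-\lambda)>0$ on $\overline\Omega$.

Write $Q_-(z,t)^{-2}=\sum_{i\ge0}q_i(t)z^{-i}$, where $q_i(t)=O(R^{-i})$. Then $w_j(a(t))=\sum_{i\le j}(j+1-i)\,t^{j-i}q_i(t)$. With $A(t)=Q_-(t,t)^{-2}$ this gives
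\begin{equation}\label{wboundary}
\frac{w_j(a(t))}{j+1}=A(t)\,t^j+O\Bigl(\frac1{j+1}\Bigr)\qquad(|t|=1).
\end{equation}
For fixed $r\in(R^{-1},1)$, the same expansion and its analogue for $y_j$ give
\begin{equation}\label{winside}
\frac{w_j(\lambda)}{j+1}=O(r^j),\quad y_j(\lambda)=O(r^j)\qquad\text{on }\Gamma_r=a(r\T).
\end{equation}

Let $\cH$ be the Hardy space $H^2(\Omega)$, with norm $\|f\circ a\|_{L^2(\T)}$. The errors in \eqref{wboundary} are square summable, so
$$W:\ell^2\to\cH,\qquad Wc=\sum_{j\ge0}\frac{c_jw_j}{j+1}$$
is a bounded operator. We call $a$ \emph{regular} if $W$ is invertible.

\begin{lemma}\label{regular}
The regular Laurent polynomials are dense in $\cJ$.
\end{lemma}

\begin{proof}
Let $\Pi:\cH\to\ell^2$ send $f$ to the Fourier coefficients of $f\circ a$ of nonnegative index. We claim that $\Pi$ is injective. If $\Pi f=0$, the Laurent series of $f\circ a$ in $R^{-1}<|t|<1$ contains only negative powers. It therefore converges for all $|t|>R^{-1}$, and $f$ is holomorphic across $\Gamma$. Green's formula gives
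$$\iint_\Omega|f'|^2=\pi\sum_jj\,|\widehat{f\circ a}(j)|^2\le0.$$
So $f$ is constant, and the constant is $0$. It follows that $a$ is regular whenever $\Pi W$ is invertible on $\ell^2$.

By \eqref{wboundary}, $\Pi W$ is the Toeplitz operator with symbol $A$ plus a Hilbert--Schmidt operator. As $A$ has a continuous logarithm, $\Pi W$ is Fredholm of index $0$. For $a(z)=z$ we have $Q=1$, and $\Pi W$ is the identity.

Let $\cJ_d$ be the set of Laurent polynomials in $\cJ$ with exponents in $[-d,d]$. This is an open subset of $\C^{2d+1}$. The matrix entries of $\Pi W$ are holomorphic on $\cJ_d$ and its norm is locally bounded, so it is a holomorphic family of operators. By the analytic Fredholm theorem, it is invertible on a dense subset of the component of $\cJ_d$ that contains $z$.

Laurent polynomials are dense in $\cJ$, so it remains to see that each of them lies in this component when $d$ is large. Write $a=\psi\circ h$, where $\psi$ is a Riemann map from the disc to $\Omega$ and $h$ is an orientation-preserving diffeomorphism of $\T$. Deform $h$ to the identity. Then deform $\psi$ to an affine map through $\psi(0)+(\psi(sz)-\psi(0))/s$, and deform that affine map to $z$. This is a compact path of smooth embeddings. Truncating their Fourier series at a large degree $d$ gives a path from $a$ to $z$ in $\cJ_d$.
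\end{proof}

We now say which eigenvalues can be prescribed. For any $a\in\cJ$, let $\varphi$ be a conformal map from $\Omega$ onto the unit disc, and let $P(w,\xi)=(1-|w|^2)/|\xi-w|^2$. For a finitely supported positive measure $\nu=\sum_i\nu_i\delta_{\lambda_i}$ on $\Omega$, with distinct $\lambda_i$, put
$$p_{a,\nu}(t)=|(\varphi\circ a)'(t)|\sum_i\nu_i\,P\bigl(\varphi(\lambda_i),\varphi(a(t))\bigr)\qquad(t\in\T).$$
This is the density with respect to $\mu_a$ of the balayage of $\nu$ onto $\Gamma$.

\begin{prop}\label{placement}
Let $a\in\cJ$ be a regular Laurent polynomial, and suppose that $p_{a,\nu}<1$ on $\T$. Then there is an $\eta>0$ with the following property. For all large $n$ there is a Laurent polynomial $e_n$, with exponents in $(-n,0]$ and coefficients $O(e^{-\eta n})$, such that each $\lambda_i$ is an eigenvalue of $T_n(a+e_n)$ of algebraic multiplicity at least $\lfloor n\nu_i\rfloor$.
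\end{prop}

\begin{proof}
Constants may depend on $a$ and $\nu$, but not on $n$. For $c\in\ell^2$ put
$$e_c(z)=\sum_{j=0}^{n-1}\frac{c_j}{j+1}z^{j+1-n},\qquad
\Psi(c)(\lambda)=(-1)^{n+1}G(\lambda)^2\,\frac{D_n(a+e_c-\lambda)}{D_{n+1}(b^\lambda)}.$$
We look for a small $c$ such that $\Psi(c)$ has the required zeros.

\emph{Step 1: a bound for $\Psi$.} For $\lambda\in\overline\Omega$, the symbol $b^\lambda(R\,\cdot)$ has no zero on $\T$, has winding number $0$, and satisfies $M(b^\lambda(R\,\cdot))=|G(\lambda)|$. By the uniform version of \eqref{nowinding},
$$|D_{n+1}(b^\lambda)|^{1/n}\to|G(\lambda)|\qquad\text{uniformly on }\overline\Omega.$$
In particular the denominator has no zero on $\overline\Omega$ for large $n$, and $\Psi$ is a polynomial map from $\ell^2$ to $\cH$.

If $\|c\|\le\tau$, then $\|e_c\|_\infty\le2\tau$, and \eqref{domination} bounds the determinant in the numerator by $D_n(|a-\lambda|+2\tau)$. The $n$-th root of this bound decreases to $M(|a-\lambda|+2\tau)$ as $n\to\infty$, which in turn decreases to $|G(\lambda)|$ as $\tau\to0$. Both limits are uniform on $\Gamma$ by Dini's theorem. So for each $\epsilon>0$ there is a $\tau>0$ such that, for large $n$,
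\begin{equation}\label{crude}
\|\Psi(c)\|_{\cH}\le e^{\epsilon n}\qquad(\|c\|\le\tau).
\end{equation}

\emph{Step 2: the derivative of $\Psi$.} Fix $r\in(R^{-1},1)$ and let $\lambda\in\Gamma_r$. Write $b=b^\lambda$ and $Y=T_{n+1}(b)^{-1}$. By Theorem~\ref{stable}, $\|Y\|=O(1)$ uniformly in $\lambda$. Since $b/b_-=Gb_+$, we have
$$\sum_{i\ge0}y_i\,\hat b(i-j)=\begin{cases}G&\text{if }j=0,\\0&\text{if }j>0.\end{cases}$$
By \eqref{winside}, dropping the terms with $i>n$ changes this row vector by $O(r^n)$ in $\ell^2$. Restricting to $j\le n$ and multiplying by $Y$, we get
\begin{equation}\label{firstrow}
G\,Y_{0,i}=y_i+O(r^n)\qquad(0\le i\le n).
\end{equation}
In particular $Y_{0,n}=O(r^n)$.

The matrix $T_n(zb)$ is obtained from $T_{n+1}(b)$ by deleting the last row and the first column. The same holds with $b+e_c/z$ in place of $b$. For $c$ near $0$, Cramer's rule therefore gives
$$D_n(a+e_c-\lambda)=(-1)^nD_{n+1}(b+e_c/z)\,\bigl[T_{n+1}(b+e_c/z)^{-1}\bigr]_{0,n}.$$
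Thus $\Psi(0)=-G^2Y_{0,n}$. For $j<n$, differentiating and writing $S=T_{n+1}(z^{j-n})$, we find
$$(j+1)\frac{\partial\Psi}{\partial c_j}(0)=G^2\bigl((YSY)_{0,n}-\tr(YS)\,Y_{0,n}\bigr).$$
A Toeplitz matrix is symmetric about its antidiagonal, and so is its inverse. Hence
$$(YSY)_{0,n}=\sum_{i=0}^jY_{0,i}Y_{i+n-j,n}=\sum_{i=0}^jY_{0,i}Y_{0,j-i}.$$
Since $w_j=\sum_{i\le j}y_iy_{j-i}$ and $\tr(YS)=O(n)$, we conclude from \eqref{firstrow} that, uniformly on $\Gamma_r$,
\begin{equation}\label{linear}
\Psi(0)=O(r^n),\qquad\frac{\partial\Psi}{\partial c_j}(0)=\frac{w_j+O(nr^n)}{j+1}\quad(0\le j<n).
\end{equation}

\emph{Step 3: reduction modulo a Blaschke product.} Put
$$B_n=\prod_i\left(\frac{\varphi-\varphi(\lambda_i)}{1-\overline{\varphi(\lambda_i)}\,\varphi}\right)^{\lfloor n\nu_i\rfloor},$$
and let $\pi_n$ be the quotient map from $\cH$ to the finite-dimensional Hilbert space $\cH/B_n\cH$. We have $|B_n|=1$ on $\Gamma$, and $|B_n|\ge e^{-nV}$ in $\Omega$, where $V$ is the Green potential of $\nu$. The function $V$ is smooth near $\Gamma$ and vanishes on it, and
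$$-\frac{\partial}{\partial r}V(a(rt))\Big|_{r=1}=p_{a,\nu}(t).$$
Choose $\theta$ with $\max p_{a,\nu}<\theta<1$. We now fix $r$ so close to $1$ that all the $\lambda_i$ lie inside $\Gamma_r$ and $V\le\theta\log(1/r)$ on $\Gamma_r$. Then $|B_n|\ge r^{\theta n}$ on $\Gamma_r$.

For $f\in\cH$, let $s$ be the sum of the principal parts of $f/B_n$ in $\Omega$. Then $f-B_ns\in B_n\cH$. Outside $\Gamma_r$, the function $s$ is, up to sign, the Cauchy integral of $f/B_n$ over $\Gamma_r$. Estimating that integral at the points of $\Gamma$ gives
\begin{equation}\label{quotient}
\|\pi_nf\|\le\|B_ns\|_{\cH}\le Cr^{-\theta n}\max_{\Gamma_r}|f|.
\end{equation}

Let $F=\pi_n\circ\Psi$. We estimate the Hilbert--Schmidt norm of $F'(0)-\pi_nW$ column by column with \eqref{quotient}, using \eqref{linear} for $j<n$ and \eqref{winside} for $j\ge n$. For some $\eta>0$ and all large $n$, we obtain
\begin{equation}\label{small}
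\|F(0)\|+\|F'(0)-\pi_nW\|\le Cn\,r^{(1-\theta)n}\le e^{-\eta n}.
\end{equation}

\emph{Step 4: solving $F(c)=0$.} Since $a$ is regular, $\pi_nW$ has a linear right inverse of norm at most $\|W^{-1}\|$. By \eqref{small}, $F'(0)$ has a right inverse $K$ with $\|K\|\le2\|W^{-1}\|$ for large $n$. The holomorphic map
$$N(v)=F(Kv)-F(0)-v\qquad(v\in\cH/B_n\cH)$$
vanishes to second order at $0$. By \eqref{crude} with $\epsilon=\eta/2$, it is $O(e^{\eta n/2})$ on a ball whose radius does not depend on $n$. The Schwarz lemma gives $\|N(v)\|\le Ce^{\eta n/2}\|v\|^2$ on that ball.

For large $n$, the map $v\mapsto-F(0)-N(v)$ thus sends the closed ball of radius $2e^{-\eta n}$ into itself. By Brouwer's theorem it has a fixed point $v$. Then $c=Kv$ satisfies $\|c\|=O(e^{-\eta n})$ and $F(c)=0$. So $\Psi(c)$ is divisible by $B_n$, and we take $e_n=e_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
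Let $a\in\cJ$ and let $\mu$ be a limit point of $(\mu_n)$. By \eqref{outside}, $U^\mu=U^{\mu_a}$ outside $\overline\Omega$. So $\mu$ is supported in $\overline\Omega$, and comparing expansions at infinity gives $\mu\in\cM(a)$.

Because $\log\omega_j=o(j)$, Laurent polynomials of degree at most $n$ with coefficients $O(e^{-\eta n})$ tend to $0$ in $\cX$. In particular, for each $m\ge2$, the closed set
$$\{a:|\hat a(-j)|\le m(1-1/m)^j\text{ for all }j\ge1\}$$
has empty interior. The symbols that extend inward therefore form a meagre set, and so do those that extend outward.

Call $\nu=\sum\nu_i\delta_{\lambda_i}$ \emph{rational} if the $\nu_i$ and the coordinates of the $\lambda_i$ are rational. Let $\cU_\nu$ be the set of $a\in\cJ$ for which all the $\lambda_i$ lie in $\Omega$ and $p_{a,\nu}<1$ on $\T$. This set is open. Indeed, when Jordan curves converge in $C^3$ to a regular Jordan curve, their normalized Riemann maps converge in $C^1$ on the closed disc \cite{Wa}, so $p_{a,\nu}$ converges uniformly.

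Let $\cU_{\nu,m}$ be the set of $a\in\cU_\nu$ such that, for some $n\ge m$ and all $i$, the matrix $T_n(a)$ has at least $\lfloor n\nu_i\rfloor$ eigenvalues in the disc $|\lambda-\lambda_i|<1/m$. This set is open, and it is dense in $\cU_\nu$ by Lemma~\ref{regular} and Proposition~\ref{placement}. So $\cU_\nu\setminus\cU_{\nu,m}$ is nowhere dense. By Baire's theorem there is a dense $G_\delta$ set of $a\in\cJ$ that extend to neither side and avoid all these countably many sets. Such an $a$ has the following property:
\begin{equation}\label{dominates}
\begin{gathered}
\text{for every rational $\nu$ with $a\in\cU_\nu$,}\\
\text{some limit point $\mu'$ of $(\mu_n)$ satisfies $\mu'\ge\nu$.}
\end{gathered}
\end{equation}
Taking for $\nu$ a small point mass already shows that $\mu_n\not\to\mu_a$.

Fix such an $a$ and let $\mu\in\cM(a)$. The measure $\varphi_*\mu_a$ has a continuous positive density $h$ on $\T$, and the condition $p_{a,\nu}<1$ reads
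\begin{equation}\label{below}
\int P(w,\xi)\,d(\varphi_*\nu)(w)<h(\xi)\qquad(\xi\in\T).
\end{equation}
By Mergelyan's theorem, each $\varphi^k$ is a uniform limit of polynomials on $\overline\Omega$. So $\int\varphi^k\,d\mu=\int\varphi^k\,d\mu_a$ for all $k\ge0$. For $s<1$ let $\sigma_s$ be the image of $\varphi_*\mu$ under $w\mapsto sw$. Comparing Fourier coefficients shows that $\int P(w,\xi)\,d\sigma_s(w)$ is the Poisson integral of $h$ at $s\xi$. This tends to $h(\xi)$ uniformly as $s\to1$.

For each $\epsilon>0$ and all $s$ close to $1$, the measure $(1-\epsilon)(\varphi^{-1})_*\sigma_s$ thus satisfies \eqref{below}. It has compact support in $\Omega$, so it can be approximated by rational measures that also satisfy \eqref{below}. We obtain rational measures $\nu^{(k)}\to\mu$ with $a\in\cU_{\nu^{(k)}}$. By \eqref{dominates} there are limit points $\mu^{(k)}\ge\nu^{(k)}$. These are probability measures and the mass of $\nu^{(k)}$ tends to $1$, so $\mu^{(k)}\to\mu$. The set of limit points is closed, and therefore contains $\mu$.
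\end{proof}

\subsection{Discussion of Theorem~\ref{random}}
The perturbations in Proposition~\ref{placement} are tuned with exponential precision. Any coarser randomness in the Fourier coefficients restores canonical distribution.

\begin{thm}\label{random}
Let $a$ be a random symbol that is almost surely admissible. Suppose that its Fourier coefficients are independent, and that
$$\sum_{j\in\Z}\ \sup_{w\in\C}\ \mathbb P\bigl(|\hat a(j)-w|\le e^{-\epsilon|j|}\bigr)<\infty\qquad\text{for every }\epsilon>0.$$
Then $\mu_n\to\mu_a$ almost surely.
\end{thm}

An example is $a=a_0+\sum_j\xi_je^{-\sqrt{|j|}}z^j$, where $a_0$ is any piecewise $C^1$ symbol and the $\xi_j$ are independent and uniform on a disc, however small.

\begin{proof}
Fix $\lambda\in\C$, $\kappa\ge1$ and $\epsilon>0$, and put $b=a-\lambda$. For $n>2\kappa$, the coefficient $x=\hat a(\kappa-n)$ occupies exactly $\kappa$ entries of $T_n(b)$. They lie in the first $\kappa$ rows and the last $\kappa$ columns. So $D_n(b)$ is a polynomial in $x$ of degree at most $\kappa$, and the coefficient of $x^\kappa$ is the complementary minor $\pm D_{n-\kappa}(z^{-\kappa}b)$.

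Condition on all the other Fourier coefficients. The inequality
\begin{equation}\label{corner}
|D_n(b)|\ge e^{-\epsilon|\kappa|n}\,|D_{n-|\kappa|}(z^{-\kappa}b)|
\end{equation}
can fail only if that minor is nonzero and $x$ is within $e^{-\epsilon n}$ of one of the $\kappa$ roots. By the Borel--Cantelli lemma, \eqref{corner} holds almost surely for all large $n$. Transposition gives the same for $\kappa\le-1$, and the case $\kappa=0$ is trivial.

By Fubini's theorem, almost surely the following holds for almost every $\lambda$: for all $\kappa$ and all rational $\epsilon>0$, the inequality \eqref{corner} is true for large $n$. For such a $\lambda\notin\Gamma(a)$, take $\kappa$ to be the winding number about $\lambda$. Then \eqref{upper} and \eqref{nowinding} give $|D_n(a-\lambda)|^{1/n}\to M(a-\lambda)$. Thus $U^{\mu_n}\to U^{\mu_a}$ almost everywhere, and $\mu_a$ is the only limit point.
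\end{proof}

\subsubsection*{Remarks.}
\begin{itemize}
\item Canonical distribution was known to appear when a small random matrix is added to $T_n(a)$; see \cite{BPZ,SV}. In Theorem~\ref{random} the matrices stay Toeplitz, and one random symbol serves for all $n$.
\item In contrast with Dehaye's ratio \cite{De}, these phenomena depend on the Cartan type. The groups $\mathrm{Sp}(2n)$ and $\mathrm{SO}(m)$, $m\ge3$, have no nontrivial one-dimensional characters. Correspondingly, their symbols satisfy $b(z)=b(1/z)$ and have no winding.
\item Two questions are not answered here. We do not know whether part (1) of Theorem~\ref{positive} holds for all bounded symbols, in particular for curves of positive area. When several components have nonzero winding number, the proof of part (2) gives a good subsequence for each component, and we do not know whether one subsequence always serves for all of them.
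\end{itemize}

\end{document}
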